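\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EW}{\mathbb E_{\rm WP}}
\newcommand{\PW}{\mathbb P_{\rm WP}}
\newcommand{\PP}{\mathbb P_{\rm Pol}}
\newcommand{\cc}{\mathbf c}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\detz}{\mathrm{det}_\zeta}

\title{The Brownian loop measure and Polyakov's path integral in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

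\begin{document}
\maketitle

\begin{abstract}
We determine the growth in the genus $g$ of Polyakov's path integral for Liouville quantum gravity with any matter central charge $\cc<1$. Up to a power of $\log g$, it equals $(2g)!\,K^g g^{(\cc-7)/2}$. This proves the $(2g)!$ law predicted by Shenker for these theories. We also show that the induced law on moduli space has a density with respect to the Weil--Petersson probability measure whose $L^p$ norms are at most powers of $\log g$. Its typical surfaces therefore have a uniform spectral gap and logarithmic diameter. The main step is a bound, valid on every closed hyperbolic surface, of the Liouville free energy by the mass of non-contractible Brownian loops.

\bigskip
\noindent\textbf{Keywords:} Brownian loop measure, Liouville quantum gravity, length spectrum, Weil--Petersson measure, large genus

\noindent\textbf{MSC 2020:} 32G15, 60J65, 60D05, 81T40
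\end{abstract}

\section{Introduction}

The Brownian loop measure of Lawler and Werner \cite{LW} is closely tied to hyperbolic geometry. Wang and Xue \cite{WX} showed that the loops homotopic to the $k$-th iterate of a primitive geodesic of length $\ell$ have mass $1/(k(e^{k\ell}-1))$; for closed surfaces this is also due to Le Jan. They used the formula to write $-\log\detz\Delta$ as a renormalized sum of such masses. In other words, the free energy of the Gaussian free field is a multiple of the area plus a contribution of the non-contractible loops. We prove a statement of this kind for an interacting field, the Liouville field, and use it to evaluate Polyakov's integral over moduli space in large genus.

Fix $\gamma\in(0,2)$ and $\mu>0$, and let $Q=2/\gamma+\gamma/2$. Let $X$ be a closed hyperbolic surface of genus $g$ and area $A=4\pi(g-1)$. Following Guillarmou, Rhodes and Vargas \cite{GRV}, its \emph{Liouville partition function} is
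\[
\Pi(X)=\Big(\frac{\detz\Delta}{A}\Big)^{-1/2}\int_\R e^{Q(2g-2)z}\,\E\big[\exp(-\mu e^{\gamma z}\cG)\big]\,\dd z .
\]
Here $\cG=\lim_{\varepsilon\to0}\int_X\varepsilon^{\gamma^2/2}e^{\gamma\phi_\varepsilon}$ is the total mass of the multiplicative chaos of the Gaussian free field $\phi$ of zero average, whose covariance is $2\pi(-\Delta)^{-1}$.

Let $M_T(X)$ be the mass of the non-contractible Brownian loops of duration at most $T$. Let $H(t)=\sum_{j\ge0}e^{-t\lambda_j}$ be the heat trace, and put $N_T(X)=\int_T^\infty(H(t)-1)\,\dd t/t$.

\begin{thm}[See Section~\ref{sec:massless}]\label{thm:L}
There is a constant $\mathsf a=\mathsf a(\gamma,\mu)$ such that for every $\eta>0$, every closed hyperbolic surface $X$ and every $T\ge1$,
\[
0\le\log\frac{\Pi(X)}{2\pi}-\mathsf aA\le\Big(\frac12+\eta\Big)M_T(X)+CN_{T/2}(X)+C,
\]
where $C$ depends only on $\gamma,\mu,\eta$.
\end{thm}

The error terms have no part proportional to the area. The proof compares $X$ with its finite covers. After discretization, the difference of the free energies is exactly half the mass of the loops that do not lift, killed by a random potential (Proposition~\ref{prop:network}). We obtain this formula by combining Gaussian interpolation with the dimensional reduction of Parisi and Sourlas \cite{PS,KLP,ADG}. That the difference is nonnegative is an instance of Ruozzi's inequality for covers \cite{Ruo}. The Ehrenpreis conjecture, proved in \cite{KM}, shows that $\mathsf a$ is the same for all surfaces.

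\subsection{The Polyakov measure in large genus}

Let $\cc=25-6Q^2\in(-\infty,1)$. The \emph{Polyakov measure} on the moduli space $\mathcal M_g$ is
\begin{equation}\label{eq:pol}
Z_X(2)\,\Big(\frac{\detz\Delta}{A}\Big)^{-\cc/2}\,\Pi(X)\;\dd\mathrm{vol}_{\rm WP}(X),
\end{equation}
where $Z_X$ is the Selberg zeta function. The three factors are the partition functions of the ghosts, the matter and the Liouville field. The zeta-regularized ghost determinant differs from $Z_X(2)$ by a factor exponential in $g$ \cite{DP}, which would only change the constant $K$ below. The total mass $\mathcal Z_g$ of \eqref{eq:pol} is Polyakov's path integral in genus $g$, and its finiteness is a main result of \cite{GRV}. We write $\PP$ and $\PW$ for the normalized Polyakov and Weil--Petersson measures.

\begin{thm}[See Section~\ref{sec:cons}]\label{thm:main}
For every $\gamma\in(0,2)$ and $\mu>0$ there are $K,C>0$ such that, for all large $g$,
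\[
(\log g)^{-C}\le\frac{\mathcal Z_g}{(2g)!\,K^g\,g^{(\cc-7)/2}}\le(\log g)^{C}.
\]
Moreover, for every $1\le p<\infty$ there is $C_p$ such that, for all large $g$,
\[
\Big\|\frac{\dd\PP}{\dd\PW}\Big\|_{L^p(\PW)}\le(\log g)^{C_p}.
\]
\end{thm}

Gross and Periwal \cite{GP} argued that the genus expansion of the bosonic string diverges, and Shenker \cite{She} predicted that closed string amplitudes grow like $(2g)!$. The evidence for $\cc<1$ comes from matrix models. For pure gravity, $\cc=0$, the Painlev\'e~I equation gives free energies of order $K^g\,\Gamma(2g-5/2)$, see \cite{DGZ}. This agrees with Theorem~\ref{thm:main}, including the power of $g$. We know of no earlier determination of the growth of $\mathcal Z_g$ from the path integral. The theorem shows in particular that the Borel transform $\sum\mathcal Z_gu^{2g}/(2g)!$ has a positive and finite radius of convergence, with a singularity on the positive axis.

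Passing from Theorem~\ref{thm:L} to Theorem~\ref{thm:main} requires exponential moments of loop masses under $\PW$. Naud \cite{Naud} proved a law of large numbers for $\log\detz\Delta$, and Hou and Wu \cite{HW} studied expected loop masses in large genus. For exponential moments one has to control subsurfaces of unbounded topology. We do this with a version of the counting of filling geodesics of Wu and Xue \cite{WuX} that is uniform in the topology (Lemma~\ref{lem:fill}).

\subsection{Geometry of Polyakov random surfaces}

By Theorem~\ref{thm:main}, an event that is polynomially rare for $\PW$ is polynomially rare for $\PP$.

\begin{cor}[See Section~\ref{sec:cons}]\label{cor:geom}
Let $\varepsilon>0$. With $\PP$-probability tending to $1$ as $g\to\infty$,
\[
\lambda_1>\tfrac3{16}-\varepsilon,\qquad \operatorname{diam}X\le C\log g,\qquad \sys X\ge\frac{1}{C\log\log g},\qquad
|\log\detz\Delta-EA|\le C\log\log g,
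\]
where $E\approx0.0538$ is the constant in \eqref{eq:det}. Moreover, the points of injectivity radius less than $\frac16\log g$ occupy a vanishing fraction of the area.
\end{cor}

\begin{remark}
We expect that the logarithms in Theorem~\ref{thm:main} can be removed, but we do not prove this. We do not compute $K$, and the endpoint $\cc=1$ is not covered.
\end{remark}

\section{Brownian loop measure on hyperbolic surfaces}\label{sec:loops}

Let $\mathcal P$ be the set of unoriented primitive closed geodesics of $X$. Those of length at most $1$ are called \emph{short}. They are simple and have disjoint standard collars \cite[Ch.~4]{Bus}. We call a point \emph{thick} unless it lies at depth more than $1$ in such a collar. Thick points have injectivity radius bounded below. For $0<\sigma\le1/2$ put
\[
R_\sigma=\sum_{\alpha\in\mathcal P}e^{-(1+\sigma)\ell(\alpha)},\qquad \Theta=\sum_{\alpha\text{ short}}\frac1{\ell(\alpha)}.
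\]

Brownian motion has generator $\Delta$. The loops with duration in $\dd t$ have mass $H(t)\,\dd t/t$. The contractible ones contribute at most $Ae^{-t/4}/(4\pi t)$ to $H(t)$, and the others contribute
\begin{equation}\label{eq:S}
S(t)=2\sum_{\alpha\in\mathcal P}\sum_{k\ge1}\frac{e^{-t/4}}{\sqrt{4\pi t}}\,\frac{\ell(\alpha)}{2\sinh(k\ell(\alpha)/2)}\,e^{-k^2\ell(\alpha)^2/4t}.
\end{equation}
Each term belongs to one homotopy class \cite{WX}, and $M_T=\int_0^TS(t)\,\dd t/t$. Integrating a term against $e^{-\sigma(1+\sigma)t}\dd t/t$ gives
\begin{equation}\label{eq:mass}
\frac1k\,\frac{e^{-\sigma k\ell}}{e^{k\ell}-1},
\end{equation}
see \cite{WX} for $\sigma=0$ and \cite{LeW} in general. The total mass attached to one $\alpha\in\mathcal P$ is thus
\[
\mathfrak m(\ell)=-2\sum_{n\ge1}\log(1-e^{-n\ell}),\qquad\text{and}\quad \mathfrak m(\ell)\asymp1/\ell\quad\text{for }\ell\le1 .
\]
Using \eqref{eq:mass} with $\sigma=1/T$ for the geodesics that are not short, we get for $T\ge2$
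\begin{equation}\label{eq:MT}
M_T\le\sum_{\alpha\text{ short}}\mathfrak m(\ell(\alpha))+CR_{1/T}.
\end{equation}
The length spectrum formula for the determinant \cite{Naud,WX} states that, up to an additive constant, $EA-\log\detz\Delta$ equals $\int_0^1S\,\dd t/t+\int_1^\infty(S-1)\,\dd t/t$. Hence, for $T\ge4\log A$,
\begin{equation}\label{eq:det}
EA-\log\detz\Delta=M_T+N_T-\log T+O(1).
\end{equation}

\begin{lem}\label{lem:count}
\textup{(a)} A compact hyperbolic surface $Y$ with possibly empty geodesic boundary satisfies $R_\sigma(Y)\le C|\chi(Y)|\log(1/\sigma)$.

\textup{(b)} Let $L\ge1$, and let $k$ be the largest number of disjoint simple closed geodesics of length at most $10L$ on $X$. Then
\[
R_\sigma(X)\le C\log(1/\sigma)\big(L^4k+e^{-L/4}(g+\Theta)\big).
\]
\end{lem}

\begin{proof}
By doubling we may assume in (a) that $Y=X$ is closed. Call a closed geodesic \emph{ordinary} if it is not an iterate of a short one, and let $S^\flat$ be the part of \eqref{eq:S} due to ordinary geodesics. At most $Cge^u$ of them have length at most $u$ \cite[Lem.~6.6.4]{Bus}. By \eqref{eq:mass},
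\begin{equation}\label{eq:Rint}
R_\sigma\le\#\{\text{short geodesics}\}+\int_0^\infty e^{-\sigma t}S^\flat(t)\frac{\dd t}t .
\end{equation}

(a) The times $t\le1$ contribute $O(g)$, so it suffices to show $S^\flat(t)\le CA$ for $t\ge1$. At a thick root $x$ we have $p_t(x,x)\le p_1(x,x)\le C$. A loop in an ordinary class with a non-thick root $x$ must reach the boundary of the collar of $x$. By the strong Markov property, such loops have density at most $\sup p_u(y,x)$, over $u>0$ and $y$ on this boundary. By the maximum principle we may replace $x$ here by a point at depth $1$. The two points are then thick and at distance at least $1$, so the supremum is bounded.

(b) Take a maximal family of essential simple loops in the thick part, of length at most $10L$ and at mutual distance at least $1$. They lie in at most $k$ isotopy classes. In the annular cover of a class, the distance from such a loop to the core ranges in an interval of length $O(L)$. Since all these loops cross a fixed line perpendicular to the core, each class contains $O(L)$ of them.

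An ordinary geodesic of length at most $10L$ either meets the boundary of a short collar, or contains an essential simple loop in the thick part. In both cases it passes within distance $2$ of one of $O(L^2k)$ fixed thick points. At most $Ce^u$ closed geodesics of length at most $u$ pass near a given thick point. So the sum of $e^{-\ell}$ over the ordinary geodesics of length at most $10L$ is $O(L^3k)$.

As $e^{-t/4-\ell^2/4t}\le e^{-\ell/2}$, these geodesics contribute $O(L^4k)$ to both $\int_0^LS^\flat\,\dd t/t$ and $S(L)$. The longer ordinary geodesics contribute $O(ge^{-L})$, by the Gaussian factor in \eqref{eq:S}. The remaining terms of $H(L)$ are $O(e^{-L/4}(g+\Theta))$. Finally $S^\flat(t)\le H(L)$ for $t\ge L$, and \eqref{eq:Rint} gives the claim.
\end{proof}

\section{The Liouville partition function and non-contractible loops}

\subsection{On finite networks}

A \emph{network} is a finite set $I$ with masses $a_i>0$, weights $\mu_i>0$ and an operator $L$. We require that $L$ is symmetric for $\langle f,f'\rangle=\sum a_if_if'_i$ and that $-L$ generates an irreducible Markov chain. We write $A=\sum a_i$, let $p_t(i,j)$ be the transition density with respect to the masses, and let $H(t)$ be its trace. For $m>0$ and $b\in\R$ set
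\[
U(\phi)=\tfrac12\langle\phi,(L+m^2)\phi\rangle-2\pi b\langle1,\phi\rangle+2\pi\sum_ia_i\mu_ie^{\gamma\phi_i},\qquad
F(I,b)=\log\int_{\R^I}e^{-U(\phi)/2\pi}\,\dd\phi .
\]
We use the following form of dimensional reduction.

\begin{thm}[Albeverio--De Vecchi--Gubinelli \cite{ADG}]\label{thm:DR}
Let $V\ge0$ be a smooth convex function on a Euclidean space, growing at most exponentially together with its first two derivatives. Let $\xi$ be a white noise on $\R^2$ with values in this space and variance $8\pi^2$. Then $(-\Delta_y+m^2)\Phi+\nabla V(\Phi)=\xi$ has a unique solution of subexponential growth. The density of $\Phi(0)$ is proportional to $\exp\big(-(\frac12m^2|\phi|^2+V(\phi))/2\pi\big)$.
\end{thm}

This applies to $U$, since the shift $\phi\mapsto\phi+2\pi b/m^2$ removes the linear term.

Let $\tilde I$ be a normal cover of $I$ of degree $n$. This means that a group $\Gamma$ of order $n$ acts freely on the network $\tilde I$, preserving all its data, with quotient $I$. Let $\xi$ and $\tilde\xi$ be independent noises for $I$ and $\tilde I$, and lift $\xi$ to $\tilde I$. For $\theta\in[0,1]$ let $\Phi_\theta$ be the solution on $\tilde I\times\R^2$ of
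\begin{equation}\label{eq:SPDE}
-\Delta_y\Phi+\nabla\tilde U(\Phi)=\xi_\theta,\qquad \xi_\theta=\sqrt\theta\,\xi+\sqrt{1-\theta}\,\tilde\xi .
\end{equation}
Put $W=m^2+2\pi\gamma^2\mu_ie^{\gamma\Phi_\theta(i,y)}$ and
\[
k_\theta(t)=\frac1n\sum_{i\in\tilde I}\ \sum_{h\in\Gamma\setminus\{1\}}a_i\,\tilde p_t(i,hi)\ \E\exp\Big(-\int_0^tW(\omega_u,\beta_u)\,\dd u\Big).
\]
Here $\omega$ is a bridge of the chain from $i$ to $hi$, and $\beta$ is a planar Brownian bridge from $0$ to $0$. They are independent of each other and of the noises. Without the exponential, the sum counts the loops in $I$ that do not lift to loops. Hence
\begin{equation}\label{eq:dom}
0\le k_\theta(t)\le e^{-m^2t}\big(H(t)-\tilde H(t)/n\big).
\end{equation}

\begin{prop}\label{prop:network}
We have
\begin{equation}\label{eq:exact}
F(I,b)-\frac1nF(\tilde I,b)=\frac12\int_0^1\dd\theta\int_0^\infty k_\theta(t)\,\frac{\dd t}t .
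\end{equation}
Suppose that $r,\tau>0$, and that the six numbers $F(I,b')$ and $F(\tilde I,b')/n$, for $b'\in\{b,b-r,b-2r\}$, lie within $Ar^2\tau$ of a common constant. Then
\begin{equation}\label{eq:long}
k_\theta(t)\le2\min(1,2\tau/t)+4\big(H(t/2)-1\big).
\end{equation}
\end{prop}

\begin{proof}
Let $G$ be the Green function of $-\Delta_y+\tilde L+W$. We first show that there is a function $f(\theta,m^2,b)$ with
\begin{equation}\label{eq:df}
\begin{gathered}
\partial_bf=\frac1n\E\langle1,\Phi_\theta(0)\rangle,\qquad
\partial_{m^2}f=-\frac1{4\pi n}\E\langle\Phi_\theta(0),\Phi_\theta(0)\rangle,\\
\partial_\theta f=\frac{2\pi}n\sum_i\sum_{h\ne1}a_i\,\E\,G\big((i,0),(hi,0)\big).
\end{gathered}
\end{equation}
Replace $\R^2$ by a square torus and keep finitely many Fourier modes of the noises. Then $\Phi_\theta$ is the minimizer of the strictly convex energy
\[
\int\Big(\tfrac12|\nabla_y\Phi|^2+\tilde U(\Phi)-\langle\xi_\theta,\Phi\rangle\Big)\dd y .
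\]
Let $-2\pi nf$ be the expected minimum per unit area. Differentiating the energy at its minimizer gives the first two formulas. The Hessian of the minimum with respect to the noise is $-G$. The covariance of $\xi_\theta$ is $8\pi^2(1+\theta J)$, where $J=\sum_{h\neq1}h$. Gaussian integration by parts therefore shows that $\partial_\theta f$ is $2\pi/n$ times the expected trace of $JG$ per unit area, taken over the retained modes.

We now remove the cutoffs. Write $\Phi_\theta=Z+w$, where $Z$ is the continuous Gaussian field that solves \eqref{eq:SPDE} with $\mu_i=0$. The maximum principle gives
\[
0\le-w\le(-\Delta_y+\tilde L+m^2)^{-1}\big(2\pi\gamma\mu_ie^{\gamma Z}\big).
\]
So all local moments of $\Phi_\theta$ and $W$ are bounded uniformly. By elliptic regularity and the maximum principle, $\Phi_\theta$ converges locally uniformly to the solution on $\R^2$ when first the number of modes and then the torus grow. Since $\Gamma$ acts freely, $\operatorname{Tr}J=0$. We may thus subtract $(1-\Delta_y)^{-1}$ from $G$, which leaves a trace class operator on the torus. The trace then converges to the kernel expression in \eqref{eq:df}, which is dominated by its finite value for $W=m^2$. Hence the increments of $f$ converge, and \eqref{eq:df} holds on $\R^2$.

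The Feynman--Kac formula and the planar return density $1/(4\pi t)$ give $\partial_\theta f=\frac12\int k_\theta(t)\,\dd t/t$. At $\theta=1$ the solution is the lift of the solution on $I$. By Theorem~\ref{thm:DR}, $f(1,\cdot)$ has the same derivatives in $(m^2,b)$ as $F(I,\cdot)$, and $f(0,\cdot)$ has the same derivatives as $F(\tilde I,\cdot)/n$. So the two sides of \eqref{eq:exact} differ by a constant. As $m\to\infty$, the right side tends to $0$ by \eqref{eq:dom}, and the left side tends to $0$ by the substitution $\phi=\psi/m$. This proves \eqref{eq:exact}.

Normalize $f$ by $f(1,\cdot)=F(I,\cdot)$, so that $F(\tilde I,\cdot)/n\le f\le F(I,\cdot)$. The function $G1$ is the expected lifetime of the process on $\tilde I\times\R^2$ killed at rate $W$. Differentiating \eqref{eq:SPDE} gives $\partial_b\Phi_\theta=2\pi G1$. Hence $\partial_b^2f=2\pi A\bar\tau$, where $\bar\tau$ is the lifetime averaged over the noises and over a starting point chosen according to mass. As $\Phi_\theta$ increases with $b$, $\bar\tau$ decreases with $b$. Therefore
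\[
2\pi Ar^2\,\bar\tau(b)\le f(b)-2f(b-r)+f(b-2r)\le4Ar^2\tau ,
\]
and $\bar\tau(b)\le\tau$.

In $k_\theta(t)$, discard the killing after time $t/2$ and allow $h=1$. The first half of $\beta$ has density at most $2$ with respect to free Brownian motion. This gives
\[
k_\theta(t)\le\frac2n\sum_{i,j\in\tilde I}a_ia_j\,P(i,j)\,p_{t/2}(j,i),
\]
where $p$ is evaluated at the images in $I$. The kernel $P\le\tilde p_{t/2}$ is the density of the first coordinate of the killed process at time $t/2$, averaged over the noises. Write $p_{t/2}=1/A+q$. The constant contributes twice the average survival probability, which is at most $2\min(1,2\tau/t)$ by Markov's inequality. By Cauchy--Schwarz, $q$ contributes at most
\[
2\sum_{i,j\in I}a_ia_j\,p_{t/2}(i,j)|q(j,i)|\le2\sqrt{H(t)(H(t)-1)}\le4\big(H(t/2)-1\big).\qedhere
\]
\end{proof}

\subsection{On hyperbolic surfaces}

Let $\phi$ be the field on $X$ with covariance $2\pi(m^2-\Delta)^{-1}$. Let $\cG_m$ be the mass of its chaos, normalized by $\varepsilon^{\gamma^2/2}$ as before. Define
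\begin{align}
F_m(X,b)&=-\tfrac12\log\detz(m^2-\Delta)+\log\E\exp\Big(b\int_X\phi-\mu\cG_m\Big)\label{eq:Fm}\\
&=-\tfrac12\log\detz(m^2-\Delta)+\frac{\pi b^2A}{m^2}+\log\E\exp\big(-\mu e^{2\pi\gamma b/m^2}\cG_m\big).\label{eq:Fm2}
\end{align}
The second line is the Cameron--Martin formula. The determinant term is a multiple of $A$, with a coefficient depending only on $m$, plus
\[
\epsilon_m(X)=\frac12\int_0^\infty e^{-m^2t}S(t)\,\frac{\dd t}t<\infty .
\]
By \eqref{eq:mass} and the bound $Cge^u$ on the number of geodesics, $\epsilon_m(X)/A\to0$ when $\sys X\to\infty$.

Let $\tilde X$ be a normal cover of degree $n$. Note that $H-\tilde H/n\le S$. By Lemma~\ref{lem:approx}, Proposition~\ref{prop:network} passes to the continuum and gives
\begin{equation}\label{eq:cover}
0\le F_m(X,b)-\tfrac1nF_m(\tilde X,b)\le\epsilon_m(X).
\end{equation}
Using \eqref{eq:dom} for $t\le T$ and \eqref{eq:long} for $t>T$, where $T\ge1$, it also gives
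\begin{equation}\label{eq:cover2}
F_m(X,b)-\tfrac1nF_m(\tilde X,b)\le\tfrac12M_T+2N_{T/2}+1+\log(1+2\tau).
\end{equation}
Here $Ar^2\tau$ is the largest of $|F_m(X,b')|$ and $|F_m(\tilde X,b')|/n$ for $b'\in\{b,b-r,b-2r\}$.

\begin{lem}\label{lem:univ}
The infimum $\mathsf a_m(b)$ of $F_m(\tilde X,b)/\operatorname{Area}(\tilde X)$ over the finite normal covers $\tilde X$ of $X$ does not depend on $X$.
\end{lem}

\begin{proof}
By \eqref{eq:cover} the ratio decreases along normal covers, and the infimum is within $\epsilon_m(X)/A$ of $F_m(X,b)/A$. It is unchanged when $X$ is replaced by any finite cover $X'$, because the covers of $X'$ that are normal over $X$ are cofinal.

By \cite{KM}, any two closed hyperbolic surfaces have finite covers $X$ and $Y$ related by a $(1+\varepsilon)$-bi-Lipschitz homeomorphism $\psi$, for every $\varepsilon>0$. Passing to further covers, we may assume that both systoles exceed $1/\varepsilon$. It suffices to show that the last terms of \eqref{eq:Fm2} for $X$ and $Y$ differ by $o(1)A$ as $\varepsilon\to0$, with $m$ and $b$ fixed.

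On $\mathbb H$ the covariance is a positive function of the distance $d$. It has a logarithmic singularity at $0$, and it decays together with its derivative like $e^{-sd}$ for some $s>1$. Multiplying $d$ by $1+O(\varepsilon)$ changes it by at most $o(1)e^{-s'd}$, for a fixed $s'\in(1,s)$. Now sum over the Fuchsian group. If $D$ is the difference between the covariance of $X$ and the pullback of that of $Y$, we obtain
\[
\sum_{B,B'}\sup_{B\times B'}|D|=o(1)A,
\]
where $B,B'$ run over a cover of $X$ by unit balls with bounded overlap. The densities of the two expected chaos measures are uniformly within $o(1)$ of the same constant.

Interpolate linearly between the two covariances and between the two expected measures. Let $\nu$ be the resulting chaos, including the constant factor in \eqref{eq:Fm2}. Write $\langle\cdot\rangle$ for the expectation tilted by $e^{-\nu(X)}$. By Kahane's interpolation formula (see \cite{RV}), applied to mollified fields, the derivative of $\log\E e^{-\nu(X)}$ is
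\[
\frac{\gamma^2}2\Big\langle\iint D\,\dd\nu\,\dd\nu\Big\rangle+o(1)\langle\nu(X)\rangle .
\]
The covariances are nonnegative, so decreasing functions of the field are positively correlated \cite{Pitt}. Since $x^2e^{-x}\le1$,
\[
\langle\nu(B)^2\rangle\le\frac{\E e^{-\nu(X\setminus B)}}{\E e^{-\nu(B)}\;\E e^{-\nu(X\setminus B)}}\le e^{\E\nu(B)}=O(1).
\]
The derivative is therefore $o(1)A$, uniformly in the mollification.
\end{proof}

\subsection{Removing the mass}\label{sec:massless}

\begin{proof}[Proof of Theorem~\ref{thm:L}]
The average of $\phi$ in \eqref{eq:Fm} has variance $2\pi/(m^2A)$ and is independent of the rest of the field. If $\cG^0_m$ denotes the chaos of the rest, then
\[
e^{F_m(X,b)}=\frac{m\sqrt A}{2\pi\,\detz(m^2-\Delta)^{1/2}}\int_\R e^{bAz-m^2Az^2/4\pi}\,\E\exp(-\mu e^{\gamma z}\cG_m^0)\,\dd z .
\]
As $m\to0$, we have $\detz(m^2-\Delta)/m^2\to\detz\Delta$, and $\cG^0_m\to\cG$ in law with bounded negative moments of all orders \cite{RV}. So $F_m(X,b)$ has a finite limit for every $b>0$, locally uniformly by convexity. At $b=Q/2\pi$ the limit is $\log(\Pi(X)/2\pi)$.

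Put $D(b)=F_m(X,b)-\mathsf a_m(b)A$ and $\Psi=\frac12M_T+2N_{T/2}$. By \eqref{eq:cover}, $0\le D\le\epsilon_m(X)$. Let $0<b_0<b_1<b_2$, and suppose that
\begin{equation}\label{eq:hyp}
|F_m(X,b)|\le C_0A+D(b)\qquad\text{for }b\in[b_0,b_2].
\end{equation}
We claim that for $0<\eta<1$,
\begin{equation}\label{eq:boot}
D(b)\le\frac{\Psi}{1-\eta}+C\qquad\text{for }b\in[b_1,b_2],
\end{equation}
where $C$ depends only on $C_0$, $b_1-b_0$ and $\eta$.

Let $u_j$ be the supremum of $D$ on $[b_0+2^{-j}(b_1-b_0),b_2]$. Apply \eqref{eq:cover2} with $r=2^{-j-2}(b_1-b_0)$, for which $Ar^2\tau\le C_0A+2u_{j+1}$. Taking the supremum over covers gives
\[
u_j\le\Psi+C(j+1)+\log(1+u_{j+1})\le\Psi+C'(j+1)+\eta u_{j+1}.
\]
The sequence $u_j$ is bounded by $\epsilon_m(X)$, so iteration proves \eqref{eq:boot}.

Apply this first to one fixed surface, with $T=1$. There \eqref{eq:hyp} holds uniformly for small $m$, since $F_m$ converges. Hence $D$ is bounded, and so $\mathsf a_m(b)$ is bounded as $m\to0$, locally uniformly in $b>0$. By Lemma~\ref{lem:univ}, \eqref{eq:hyp} now holds with one $C_0$ for all surfaces and all small $m$. Finally let $m\to0$ in \eqref{eq:boot}, at $b=Q/2\pi$, along a sequence for which $\mathsf a_m(Q/2\pi)$ converges to some $\mathsf a$.
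\end{proof}

\section{Brownian loop measure on random surfaces}

In this section $g$ is large. We bound exponential moments of $R_\sigma$ and $N_T$ under $\PW$.

\subsection{Sums over multicurves}

The topological types of multicurves correspond to stable graphs $G$, with one vertex $v$ for each complementary piece and one edge $e$ for each curve. We use Mirzakhani's integration formula \cite{Mir07}. It expresses the expected sum of a function $f$ of the lengths, over the multicurves of type $G$, as
\[
\frac1{V_g|\mathrm{Aut}\,G|}\int f(\ell)\prod_vV_v(\ell)\prod_e\ell_e\,\dd\ell_e .
\]
Here $V_v(\ell)$ is the Weil--Petersson volume of the piece $v$. For a piece with $|\chi|=k$ and $n\le k+2$ boundary components, it is a polynomial of degree at most $3k$ with nonnegative coefficients. With an absolute constant $C$,
\begin{equation}\label{eq:vol}
V_v(\ell)\le V_v(0)\prod_{i=1}^n\frac{\sinh(\ell_i/2)}{\ell_i/2},\qquad V_v(0)\le C(4\pi^2)^k\,k!\,k^{-3/2},
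\end{equation}
and $V_g$ is comparable to the last expression with $k=2g-2$. See \cite{MP,NWX} for the first bound. The others follow from \cite{MZ} and the inequality $V_{g-1,n+4}\le V_{g,n+2}$ of \cite{Mir13}.

Let $j(G)$ be the total $|\chi|$ of all pieces but a largest one. Including the empty multicurve, set
\[
\Sigma_j(x)=\frac1{V_g}\sum_{G:\,j(G)=j}\frac{x^{\#\text{edges}+\#\text{vertices}}}{|\mathrm{Aut}\,G|}\prod_vV_v(0).
\]

\begin{lem}\label{lem:graphs}
Let $1\le x\le g^{0.001}$. Then $\Sigma_j(x)\le e^{Cx}(Cx^3j/g)^j$ for all $j$, and $\Sigma_j(x)\le e^{-j/4}$ for $j\ge g^{0.99}$. In particular $\Sigma_j(x)\le e^{Cx-j/4}$ for all $j$.
\end{lem}

\begin{proof}
Put $N=2g-2$ and $y=\sqrt x\,|\mathcal N|$, with $\mathcal N$ a standard Gaussian. The pairings of $h$ half-edges, with weight $x$ per edge, have total weight at most $\E y^h$. So we may sum over lists of $p$ pieces of types $(k_i,n_i)$, with a factor $1/p!$ and a weight $Cx\,k_i!\,k_i^{-3/2}y^{n_i}/n_i!$ for each piece. We then take the expectation and divide by $N!N^{-3/2}$. By Cauchy--Schwarz,
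\[
\E[e^{uy}y^h]\le2e^{xu^2}(2xh)^{h/2}.
\]

For the first bound, single out a largest piece and sum over its number of boundary components, which gives $e^y$. Its factorial term divided by $N!N^{-3/2}$ is at most $(C/N)^j$. The other $p\le j$ pieces have $h\le3j$ half-edges. We have $1/p!\le e^jj^{-p}$, and $k!\,j^{n/2-1}/n!\le j^k$ whenever $k\le j$ and $n\le k+2$. There are at most $C^j$ lists. Multiplying these bounds gives the first claim.

For the second, call a piece large if $k>N^{0.9}$, and let $z=N^{0.95}$. There are at most $N^{0.1}$ large pieces, and we again use $e^y$ for each. The choices of their sizes, their factors $Cx$ and the factor $e^{xu^2}$ with $u=N^{0.1}$ together cost at most $e^z$. For the $p$ other pieces we use $1/p!\le e^zz^{-p}$ and
\[
\frac{Cx\,k!\,(6xN)^{n/2}}{n!\,z}\le N^{0.9k}\qquad(k\le N^{0.9},\ n\le k+2).
\]
If their total size is $i$, the sum over their lists is at most $e^zz^i\le e^{3z}\lfloor i/2\rfloor!\,\lceil i/2\rceil!$.

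Thus $\Sigma_j(x)\le e^{5z}\max\prod_lr_l!/N!$. The maximum is over partitions of $N$ into at most $N^{0.1}+2$ parts $r_l\le\max(N-j,N/2)\le N-j/2$. By Stirling's formula, $\prod r_l!/N!\le e^z\prod(r_l/N)^{r_l}\le e^{z-j/2}$. This proves the second claim.
\end{proof}

\subsection{Loops of moderate duration}

\begin{lem}\label{lem:fill}
For each $t\ge1$ there is $C_t$ with the following property. Let $Y$ be a compact hyperbolic surface with geodesic boundary and $|\chi(Y)|=k$, and let $0<\sigma\le1/2$. Then
\[
\sum_{\cA}\prod_{\alpha\in\cA}te^{-(1+\sigma)\ell(\alpha)}\le\sigma^{-C_tk}\,e^{-(1+\sigma)\ell(\partial Y)/2},
\]
where $\cA$ runs over the finite sets of primitive closed geodesics that fill $Y$.
\end{lem}

\begin{proof}
A short geodesic of the double of $Y$ that crosses $\partial Y$ is the double of an arc. Its collar, of half-width $\omega$, meets $Y$ in a \emph{strip}. The strip is bounded by two segments of $\partial Y$ of length $2\omega$ and by two \emph{ends} of bounded length. There are at most $3k$ strips. Away from the strips and the short boundary components, $\partial Y$ is thick in the double. There it has an embedded neighborhood of definite width, so this part has length $O(k)$.

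Call a strip long if $\omega\ge\omega_0:=C_1\log(1/\sigma)$, with $C_1$ a large absolute constant. Then
\[
\sum_{\text{long strips}}2(\omega-\omega_0)\ge\ell(\partial Y)/2-Ck\omega_0 .
\]
A geodesic that meets the central arc of a strip traverses the strip. Let $\ell^*(\alpha)$ be obtained from $\ell(\alpha)$ by subtracting $2(\omega-\omega_0)$ for each traversal of a long strip. A filling set traverses every strip. Hence the sum in the lemma is at most
\[
e^{-(1+\sigma)(\ell(\partial Y)/2-Ck\omega_0)}\exp\Big(t\sum_{\alpha}e^{-(1+\sigma)\ell^*(\alpha)}\Big).
\]
The geodesics that traverse no long strip contribute at most $Ck\log(1/\sigma)$ to the last sum, by Lemma~\ref{lem:count}(a).

A geodesic with $n\ge1$ traversals is determined by an initial end and by the homotopy classes of the $n$ segments between consecutive traversals. A unit ball of the universal cover meets boundedly many lifts of ends. So the segments leaving a given end have total weight $\sum e^{-(1+\sigma)\,\mathrm{length}}\le C/\sigma$. Each traversal adds at least $2\omega_0$ to $\ell^*$. These geodesics therefore contribute at most $6k\sum_{n\ge1}(Ce^{-2\omega_0}/\sigma)^n\le6k$.
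\end{proof}

\begin{prop}\label{prop:R}
Fix $p,\kappa,K_1>0$ and let $\sigma=(\log g)^{-K_1}$. Then $\EW\exp(pR_\sigma-\kappa\Theta)\le(\log g)^C$.
\end{prop}

\begin{proof}
With $t=e^p$ we have
\begin{equation}\label{eq:expand}
e^{pR_\sigma}\le\sum_{\cA\subset\mathcal P\text{ finite}}\ \prod_{\alpha\in\cA}te^{-(1+\sigma)\ell(\alpha)}.
\end{equation}
Let $B$ be a sufficiently large fixed power of $1/\sigma$, and put $\Lambda=g/B^3$.

\emph{Sets of total length at most $\Lambda$.} Each connected component of $\bigcup\cA$ is a simple geodesic or fills a subsurface with geodesic boundary. These subsurfaces have disjoint interiors. By the isoperimetric inequality their total $|\chi|$, denoted by $k$, is at most $C\Lambda$. Their boundaries and the simple components form a multicurve of some type $G$, in which we mark the filled pieces. Since $k\le g-1$, we have $k\le j(G)$.

On a marked piece $v$ with $|\chi|=k_v$ we apply Lemma~\ref{lem:fill} and the bound
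\[
V_v(\ell)\le(2/\sigma)^{3k_v}V_v(\sigma\ell/2)\le(2/\sigma)^{3k_v}V_v(0)\,e^{\sigma\sum\ell_i/4}.
\]
On the other pieces we apply \eqref{eq:vol}. At most $3k$ curves bound a marked piece. Such a curve may or may not belong to $\cA$, and its length integral is at most $(1+t)\int_0^\infty\ell e^{-\sigma\ell/4}\dd\ell\le C\sigma^{-2}$. Every other curve belongs to $\cA$, and its integral is at most
\[
t\int_0^\infty e^{-(1+\sigma)\ell}\,\frac{4\sinh^2(\ell/2)}\ell\,\dd\ell\le x:=C\log(1/\sigma).
\]
The choice of the marking costs a factor $2\le x$ per vertex. So this part of \eqref{eq:expand} has expectation at most
\[
\sum_j\Sigma_j(x)B^{\min(j,C\Lambda)} .
\]
By Lemma~\ref{lem:graphs}, the terms with $j\le g/B^2$ are at most $e^{Cx}2^{-j}$, and the others are at most $e^{-j/8}$. The total is at most $(\log g)^C$.

\emph{Sets of total length more than $\Lambda$.} They contribute at most $\exp(tR_{\sigma/2}-\sigma\Lambda/2)$ to \eqref{eq:expand}. This is at most $1$ outside the event $\mathcal B=\{R_{\sigma/2}>\sigma\Lambda/2t\}$.

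\emph{The event $\mathcal B$.} Apply Lemma~\ref{lem:count}(b) with $L$ a large constant multiple of $\log\log g$, and let $k'$ be the number of disjoint geodesics appearing there. The term proportional to $g$ is then at most $\sigma\Lambda/4t$. So on $\mathcal B$,
\[
g^{0.9}\le R_{\sigma/2}\le C(\log\log g)^5k'+o(1)\Theta .
\]
With $u=(\log\log g)^6$ it follows that $pR_\sigma-\kappa\Theta\le uk'-g^{0.9}$ on $\mathcal B$. We bound $e^{uk'}$ by the sum of $e^{u\,\#\text{curves}}$ over all multicurves whose components have length at most $10L$. This gives
\[
\EW e^{uk'}\le\sum_j\Sigma_j(e^{u+10L})\le\exp(g^{o(1)}).
\]
Hence the contribution of $\mathcal B$ tends to $0$.
\end{proof}

\subsection{Loops of long duration}

Let $\varepsilon=(\log g)^{-2}$. Consider the subsurfaces $Y\subset X$ with geodesic boundary, possibly disconnected or empty, such that $|\chi(Y)|\le g-1$ and $\ell(\partial Y)\le\varepsilon|\chi(Y)|$. Let $\mathsf q(X)$ be the largest value of $|\chi(Y)|$ among them.

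\begin{prop}\label{prop:N}
We have $\EW e^{\mathsf q/10}\le C$. There is an absolute constant $K_1>1$ such that, for $T=(\log g)^{K_1}$ and uniformly in $X\in\mathcal M_g$,
\[
N_{T/2}\le o(1)\,(1+\mathsf q+\Theta).
\]
\end{prop}

\begin{proof}
If $\partial Y$ has type $G$, then $|\chi(Y)|\le j(G)$. Bound the indicator of the length constraint by $e^{2\varepsilon j(G)-2\ell(\partial Y)}$. Each curve then contributes at most $\int_0^\infty\ell e^{-\ell}\dd\ell=1$. By Lemma~\ref{lem:graphs},
\[
\EW e^{\mathsf q/10}\le\sum_j\Sigma_j(2)e^{(1/10+2\varepsilon)j}\le C .
\]

Let $n$ be the number of primitive geodesics of length at most $\varepsilon$, so that $n\le\varepsilon\Theta$. We claim that for an absolute constant $K_0$,
\begin{equation}\label{eq:small}
\#\{j\ge1:\lambda_j\le\varepsilon^{K_0}\}\le2n+\varepsilon\mathsf q .
\end{equation}
Cut $X$ along these $n$ geodesics. Divide the result into cells: the $2n$ non-thick half-collars, and the Voronoi cells of a maximal $(\varepsilon/10)$-separated set in the remainder. The cells have area between $c\varepsilon^2$ and $C$, and bounded perimeter. Their adjacency graph has $v\le C\varepsilon^{-2}g$ vertices, degrees at most $\varepsilon^{-C}$, and at most $n+1$ components.

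Half-collars and small discs satisfy uniform Poincar\'e inequalities, see \cite[Ch.~8]{Bus}. They bound the variance of a function on each cell, and the squared differences of its averages on adjacent cells, by $\varepsilon^{-C}$ times the nearby energy. By min--max, $\lambda_j(X)\ge\varepsilon^C\min(1,\lambda_j(\text{graph}))$.

Split the graph repeatedly, as long as some part has a cut with fewer than $\varepsilon^4$ edges per vertex on its smaller side. Let $d$ be the number of edges deleted. The final parts are connected, so there are at most $n+1+d$ of them. By Cheeger's inequality each has spectral gap at least $\varepsilon^C$. For $K_0$ large, the left side of \eqref{eq:small} is therefore at most $n+d$.

Let $J$ be the set of vertices that were ever on a smaller side. This happens at most $\log_2v$ times to each vertex, so $d\le C\varepsilon^{7/2}|J|$. There is a union of final parts that has at least $|J|/4$ vertices and whose complement does too. Indeed, take $J$ if $|J|\le v/2$. Otherwise follow the larger side until more than $v/4$ vertices have been split off.

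The corresponding region of $X$ and its complement both have area at least $c\varepsilon^2|J|$. Their common boundary has length at most $Cd+\varepsilon n$. Tighten it to geodesics, discarding contractible curves and parallel pairs. This does not increase the length, and it changes the areas by at most that length. If $\varepsilon^2|J|\ge C'n$ with $C'$ large, the smaller side is admissible in the definition of $\mathsf q$ and has $|\chi|\ge c'\varepsilon^2|J|$. In all cases $\varepsilon^2|J|\le C(n+\mathsf q)$. So $d\le\varepsilon(n+\mathsf q)$, which proves \eqref{eq:small}.

Take $T=\varepsilon^{-K_0-1}$. The eigenvalues above $\varepsilon^{K_0}$ contribute to $N_{T/2}$ at most $e^{-1/(4\varepsilon)}H(1)=o(1)(1+\Theta)$, since $H(1)\le C(g+\Theta)$. Let $\varsigma=\min(1,\sys X)$. Cheeger's inequality gives $\lambda_1\ge c\varsigma^2/g^2$, so each smaller eigenvalue contributes at most $C\log(g/\varsigma)$. If $\varsigma\ge g^{-2}$, their total is at most $C\varepsilon(\Theta+\mathsf q)\log g$ by \eqref{eq:small}. If $\varsigma<g^{-2}$, it is at most $Cg\log(1/\varsigma)=o(1)/\varsigma\le o(1)\Theta$.
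\end{proof}

\section{Consequences}\label{sec:cons}

Take $T$ as in Proposition~\ref{prop:N}, and write $R=R_{1/T}$ and $N=N_{T/2}$. Propositions~\ref{prop:R} and~\ref{prop:N} and Cauchy--Schwarz give, for all fixed $p,\kappa>0$,
\begin{equation}\label{eq:moments}
\EW\exp\big(p(R+N)-\kappa\Theta\big)\le(\log g)^{C(p,\kappa)} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The density in \eqref{eq:pol} is $2\pi A^{\cc/2}e^{(\mathsf a-\cc E/2)A}\rho(X)$, where
\[
\log\rho=\log Z_X(2)+\frac\cc2\big(EA-\log\detz\Delta\big)+\Big(\log\frac{\Pi(X)}{2\pi}-\mathsf aA\Big).
\]
Since $Z_X(2)=\prod_{\alpha\in\mathcal P}\prod_{n\ge2}(1-e^{-n\ell(\alpha)})^2$, we have
\[
\log Z_X(2)\le\sum_{\alpha\text{ short}}\Big(-\mathfrak m(\ell(\alpha))+2\log\frac2{\ell(\alpha)}\Big).
\]
By Theorem~\ref{thm:L} and \eqref{eq:det}, the other two terms of $\log\rho$ add up to at most $\beta M_T+CN+C\log T$, where $\beta=\frac12(1+\max(\cc,0))+\eta$. As $\cc<1$, we can choose $\eta$ so that $\beta<1$. The ghosts then outweigh the loops around short geodesics. There are at most $CR$ short geodesics, so \eqref{eq:MT} gives a $\kappa>0$ with
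\begin{equation}\label{eq:rho}
\log\rho\le C(R+N+\log\log g)-\kappa\Theta .
\end{equation}
By \eqref{eq:moments}, $\EW\rho^p\le(\log g)^{C_p}$ for every $p$.

For the lower bound, the event that there is no short geodesic has probability bounded below \cite{MP}. By \eqref{eq:moments} and Markov's inequality, the same is true of its intersection with $\{R+N\le C\log\log g\}$. On this intersection $\log Z_X(2)\ge-CR$, and the determinant term is $O(\log\log g)$ by \eqref{eq:MT} and \eqref{eq:det}. The Liouville term is nonnegative by Theorem~\ref{thm:L}. Hence $\EW\rho\ge(\log g)^{-C}$.

Both claims now follow from
\[
\frac{\dd\PP}{\dd\PW}=\frac\rho{\EW\rho},\qquad
\mathcal Z_g=2\pi A^{\cc/2}e^{(\mathsf a-\cc E/2)A}\,V_g\,\EW\rho,
\]
and $V_g\asymp(2g)!\,(4\pi^2)^{2g}g^{-7/2}$. The constant is $K=16\pi^4e^{4\pi\mathsf a-2\pi\cc E}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
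By \eqref{eq:rho} and \eqref{eq:moments}, the $\PP$-expectation of $\exp(R+N+\kappa\Theta/2)$ is at most a power of $\log g$. So $R+N+\Theta\le C\log\log g$ with probability tending to $1$. This bounds the systole, and also the determinant by \eqref{eq:MT} and \eqref{eq:det}.

Theorem~\ref{thm:main} with $p=2$ gives $\PP(\mathcal E)\le(\log g)^C\,\PW(\mathcal E)^{1/2}$ for every event $\mathcal E$. Lipnowski and Wright \cite{LiW} proved that $\PW(\lambda_1\le\frac14-s^2)\le g^{1-4s+o(1)}$, which is a negative power of $g$ for $s>1/4$. The statement on the injectivity radius also fails with polynomially small $\PW$-probability \cite{Monk}. Both therefore transfer to $\PP$. Finally, the spectral gap bounds the Cheeger constant from below by Buser's inequality. Balls then grow exponentially until they cover half of $X$, and with the bound on the systole this gives $\operatorname{diam}X\le C\log g$.
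\end{proof}

\appendix
\section{Approximation by finite networks}

\begin{lem}\label{lem:approx}
Let $m>0$, and let $\tilde X\to X$ be a normal cover of degree $n$. There are networks $I_\delta$ of total mass $A$, normal covers $\tilde I_\delta$ of degree $n$, and constants $c_\delta$ such that, as $\delta\to0$,
\[
F(I_\delta,b)-c_\delta\to F_m(X,b),\qquad F(\tilde I_\delta,b)-nc_\delta\to F_m(\tilde X,b)
\]
for every $b$. Moreover $H_\delta-\tilde H_\delta/n$ converges to $H-\tilde H/n$ in $L^1((0,T),\dd t/t)$, and $H_\delta-1$ converges to $H-1$ in $L^1((T,\infty),\dd t/t)$, for every $T>0$.
\end{lem}

\begin{proof}
Constants may depend on $\tilde X$ and $m$. Let $I_\delta$ be a maximal $\delta$-separated subset of $X$, and let $a_i$ be the area of the Voronoi cell of $i$. Replace the triangles of a Delaunay triangulation by Euclidean triangles with the same sides. This gives a flat cone metric that is $(1+O(\delta^2))$-bi-Lipschitz to $X$. Take a Delaunay triangulation of this flat metric. Its triangles have size comparable to $\delta$ and angles bounded below, and its cotangent weights are nonnegative \cite{BS}. Define $L$ by these weights, so that $\langle f,Lf\rangle$ is the energy of the piecewise linear extension of $f$. Lift everything to $\tilde X$.

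\emph{Heat kernels.} This is a finite element scheme. On both surfaces its eigenvalues and spectral projections converge to those of $-\Delta$ by min--max, if functions on vertices are viewed as constant on cells. The Nash inequality of the surface passes to the network through the piecewise linear extension. By \cite{CKS},
\[
p_t(i,j)\le Ct^{-1}e^{-c\,d(i,j)/\sqrt t}\qquad(\delta^2\le t\le1).
\]
So the heat operators converge in trace norm for each $t>0$. With the convergence of $\lambda_1$, this proves the claim on $(T,\infty)$.

A loop that does not lift has endpoints in $\tilde X$ at distance at least $\sys X$. The displayed bound makes the mass of such loops with duration in $[\delta^2,t_0]$ small with $t_0$, uniformly in $\delta$. Those of duration less than $\delta^2$ are negligible, since they make at least $c/\delta$ jumps at rate at most $C\delta^{-2}$. This proves the claim on $(0,T)$. The identity
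\[
\tfrac1n\log\det(\tilde L+m^2)-\log\det(L+m^2)=\int_0^\infty e^{-m^2t}\big(H_\delta-\tilde H_\delta/n\big)\frac{\dd t}t
\]
has an exact analogue for the zeta-regularized determinants. Hence the Gaussian parts of the free energies converge as stated, for a suitable $c_\delta$.

\emph{Chaos.} Let $\phi$ be the network field with covariance $2\pi(L+m^2)^{-1}$, on either surface. The covariances converge in $L^1$ by the above. They also satisfy
\begin{equation}\label{eq:logcov}
\E\phi_i\phi_j\le-\log\max(d(i,j),\delta)+C .
\end{equation}
To see this, use the variational description of variances by the energy. Compare a piecewise linear function at $i$ with its average on a circle of radius $C\delta$ around $i$. The difference is controlled by the energy inside the circle, and the average by the energy outside. This gives $\Var\phi_i\le\log(1/\delta)+C$. Testing with the interpolation of a truncated logarithm gives $\Var(\phi_i-\phi_j)\ge2\log(d(i,j)/\delta)-C$. The two bounds imply \eqref{eq:logcov}.

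By \eqref{eq:logcov} and Kahane's inequality, the measures with density $\exp(\gamma\phi_i-\frac{\gamma^2}2\Var\phi_i)$ on the cell of $i$ have uniformly integrable masses. By Shamov's approximation theorem \cite{Sha}, they converge in law to the continuum chaos whose mean is the area measure.

Choose $\mu_i$ so that, on $X$, $a_i\mu_i\E e^{\gamma\phi_i}$ is the expected contribution of the cell of $i$ to $\mu\cG_m$. Then $\sum a_i\mu_ie^{\gamma\phi_i}$ converges in law to $\mu\cG_m$. On $\tilde X$ the lifted weights produce the additional factor
\[
\exp\Big(-\pi\gamma^2\int_0^\infty e^{-m^2t}\big(p_t(i,i)-\tilde p_t(i,i)\big)\dd t\Big)\le1 .
\]
By the heat kernel estimates it converges in measure to its continuum analogue, which is the ratio of the expected chaos densities of $\tilde X$ and $X$. So the same convergence holds on $\tilde X$. Formula \eqref{eq:Fm2} and its network version complete the proof.
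\end{proof}

\end{document}
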